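\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\poly}{\operatorname{poly}}

\title{NP-Hardness of Learning Monotone Formulas\\ by Monotone Real Circuits of Subexponential Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove three hardness results about fitting monotone circuits to labelled examples.
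\begin{enumerate}
\item For some $\varepsilon>0$, it is $\NP$-hard to tell whether a samplable distribution of $n$-bit examples is labelled perfectly by a monotone \emph{formula} of size $n$, or whether no monotone circuit of size $2^{n^\varepsilon}$, even with real-valued gates, reaches accuracy $1/2+2^{-n^\varepsilon}$. Under the randomised Exponential-Time Hypothesis (rETH), learning monotone formulas by monotone circuits of any size therefore takes time $2^{n^{\Omega(1)}}$. Cavalar, de Rezende, Gray and Santhanam had proved the bound $n^{\Omega(\log n)}$, for hypotheses of size $n^{(\log n)^{1-\alpha}}$.
\item The least size of a monotone circuit consistent with $m$ examples is $\NP$-hard to approximate within $m^{1-\delta}$, under randomised reductions.
\item Assuming the Small-Set Expansion Hypothesis and $\NP\not\subseteq\mathsf{BPP}$, even monotone DNFs cannot be learned by monotone circuits in polynomial time.
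\end{enumerate}
\end{abstract}

\section{Introduction}

\paragraph{Meta-Complexity.}
How small can a circuit be if it must agree with a given list of $m$ labelled examples? For general circuits this question is $\NP$-hard~\cite{ILO20}, and Hirahara~\cite{H22} showed that it stays hard within a subpolynomial factor. For monotone circuits, Cavalar, de Rezende, Gray and Santhanam~\cite{CRGS26} reached the factor $m^{1-\delta}$. Their result excludes running time $m^{o(\log m)}$ under rETH, but it does not give $\NP$-hardness.

\paragraph{Learning.}
Cryptographic assumptions make formulas hard to learn, whatever hypothesis the learner outputs~\cite{KV94}. There are barriers to deriving the same conclusion from $\NP$-hardness~\cite{ABX08}, so worst-case results restrict the hypothesis. For example, DNFs are $\NP$-hard to learn by ORs of halfspaces~\cite{ABFKP08}. The main theorem of~\cite{CRGS26} allows a much richer class: under rETH, learning monotone formulas of size $n$ by monotone circuits of size $n^{(\log n)^{1-\alpha}}$ takes time $n^{\Omega(\log n)}$. Exhaustive search takes time $2^{O(n\log n)}$. We show that, under the same assumption, the true complexity is $2^{n^{\Theta(1)}}$, with no bound on the size of the hypothesis.

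\subsection{Our Results}

Our main theorem concerns the Monotone Circuit-Formula Gap Learning problem of~\cite{CRGS26}. Its soundness holds against \emph{monotone real circuits}~\cite{P97}, whose gates are arbitrary nondecreasing functions of two real numbers. These include monotone Boolean circuits. They also simulate, with linear overhead, neural networks of any depth with nonnegative weights and nondecreasing activations.

\begin{theorem}\label{thm:gap}
For some $\varepsilon>0$, the following problem is $\NP$-hard under deterministic many-one reductions. Given a circuit that samples labelled examples from $\{0,1\}^n\times\{0,1\}$, distinguish between these cases:
\begin{description}
\item[Yes:] some monotone formula of size at most $n$ is correct on every example in the support;
\item[No:] every monotone real circuit of size at most $2^{n^\varepsilon}$ has accuracy less than $1/2+2^{-n^\varepsilon}$.
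\end{description}
In the first case the concept also has a constant-depth monotone threshold circuit of size $n$.
\end{theorem}

In~\cite{CRGS26} the reduction from a 3-CNF on $v$ variables takes time $2^{\Omega(\sqrt v)}$, the gap is $n$ versus $n^{\Omega(\log n)}$, and the advantage is constant. Theorem~\ref{thm:gap} improves all three parameters while keeping formulas as the concept class. It has the following consequences.

\begin{theorem}\label{thm:pac}
Consider learners that output a monotone circuit, of any size.
\begin{enumerate}
\item Unless $\NP=\mathsf{RP}$, monotone formulas of size $n$ cannot be learned in polynomial time, even with advantage $1/\poly(n)$.
\item Under rETH, they cannot be learned in time $2^{o(n^\varepsilon)}$, even with advantage $2^{-o(n^\varepsilon)}$.
\item Under rETH, for every $a>0$ there is $b$ such that neither of these classes of $n$-variable functions can be learned in time $n^{(\log n)^a}$: monotone formulas of size $(\log n)^b$, and monotone AND/OR circuits of unbounded fan-in, size $n$ and depth $b$.
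\end{enumerate}
The same holds for learners that always output a monotone real circuit, provided that its size and evaluation time obey the time bound.
\end{theorem}

The counterpart of item~3 in~\cite{CRGS26} gives time $n^{\Omega(\log\log n)}$ for formulas of size $(\log n)^{O(\log\log n)}$.

\begin{theorem}\label{thm:size}
Consider approximating the least size of a monotone circuit, or of a monotone formula, consistent with $m$ given examples.
\begin{enumerate}
\item For every $\delta\in(0,1)$, the factor $m^{1-\delta}$ is $\NP$-hard under randomised reductions, and it requires time $2^{m^{\Omega(\delta)}}$ under rETH.
\item Under rETH, for every $a>0$ there is $b$ such that the factor $m/(\log m)^b$ cannot be achieved in time $m^{(\log m)^a}$, even for examples with at most $(\log m)^b$ bits.
\end{enumerate}
\end{theorem}

If any monotone function fits $m$ examples of $n$ bits, then a monotone DNF with at most $mn$ gates does. So the factor in item~2 is optimal up to the power of the logarithm.

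The same method applies to depth two, under an additional worst-case assumption.

\begin{theorem}\label{thm:dnf}
Assume the Small-Set Expansion Hypothesis~\cite{RS10} and $\NP\not\subseteq\mathsf{BPP}$. Then monotone DNFs cannot be PAC-learned by monotone circuits in polynomial time.
\end{theorem}

We do not prove Theorem~\ref{thm:dnf} from $\NP\ne\mathsf{RP}$ alone. We also make no attempt to optimise $\varepsilon$, which is small.

\subsection{Technical Overview}

\paragraph{Overall approach.}
The reduction in~\cite{CRGS26} lifts a gap in Resolution width, building on~\cite{AM20,GGKS20}. Small circuits then come from narrow refutations, which can be found in quasipolynomial time. This stands in the way of $\NP$-hardness. We start instead from a linear space $\cU$ of matrices over $\F_p$. Either $\cU$ contains a rank-one matrix $ww^\top$, or all its nonzero matrices have rank greater than a polynomially large parameter $\kappa$.

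\paragraph{The examples.}
An example consists of blocks, and each block has many slots that can hold a matrix. A positive example fills one slot per block, with matrices that sum to zero. A negative example fills every slot. The matrices in one of its blocks are drawn from a coset of
\[
W_b=\cU^\perp+\{bc^\top : c \text{ a vector}\},
\]
where the random vector $b$ is shared among the blocks.

Suppose that $ww^\top\in\cU$ and $w^\top b=0$. Then $w^\top Aw$ takes one value on all matrices $A$ in a block. A monotone formula can recover this value with an OR over the slots, and then test the sum. Because $b$ is shared, this works for all blocks at once with probability $1/p$. Using $p$ shifts of $b$ makes it certain.

If all ranks are large, a fixed function has almost the same average on the cosets as on the whole space. A function that reads several slots of one block could still notice the difference. However, the approximation method replaces a small monotone circuit by an OR of terms, each reading one slot in each of a few blocks. Such terms cannot favour the positive examples.

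\paragraph{Earlier ideas that we use.}
The approximation method is due to Razborov~\cite{R85} and was extended to real circuits by Pudl\'ak~\cite{P97}. Positive inputs with bounded independence appear in~\cite{HR00,CKR22}, and our use of spread families follows~\cite{ALWZ21,LMMPZ22}. The link between rank-one noise and the rank of a Fourier character is familiar from the short code~\cite{BGHMRS15,KS17}.

The rank problem was studied by Khot and Saket~\cite{KS17} and by Guruswami, Ren and Tang~\cite{GRT26}, who obtain subpolynomial gaps in characteristic two. We need a polynomial gap, so Section~\ref{sec:rank} proves one in full. That proof borrows an idea from the polynomial-factor hardness of the closest vector problem~\cite{O26}: record many powers of a polynomial that interpolates the witness, and decode with Hankel matrices over a function field.

\section{Preliminaries}

\subsection{Basic Complexity}

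A monotone real circuit has variables and constants as inputs, nondecreasing functions $\mathbb{R}^2\to\mathbb{R}$ as gates, and a Boolean output. Its size is the number of gates. The \emph{accuracy} of a hypothesis is the probability that it predicts the label of a random example. A learner has \emph{advantage} $\gamma$ if, for every concept in the class and every distribution of inputs, it outputs a hypothesis of accuracy at least $1/2+\gamma$ with probability at least $2/3$. A PAC learner gives advantage $1/4$.

We reduce from 3-colouring of connected graphs with vertex set $\{0,\dots,v\}$. This problem is $\NP$-complete, and under rETH it has no randomised algorithm running in time $2^{o(v)}$~\cite{IPZ01}. We also use Valiant's theorem that majority has monotone formulas of logarithmic depth~\cite{V84}. The same then holds for threshold gates with polynomially bounded nonnegative integer weights.

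\subsection{Approximators for Average-Case Lower Bounds}

Fix a finite set $\Omega$, a set $[B]$ of \emph{blocks}, an integer $1\le\ell\le B/2$, and a real $C>1$. An \emph{item} is an element of $[B]\times\Omega$. A \emph{term} $\tau$ is a set of items with at most one item per block, and $\dom\tau$ is its set of blocks. We write $\Omega^J$ for the set of terms with domain $J$. Each item has an encoding in $\{0,1\}^N$. A set $\Gamma$ of items is encoded by the bitwise OR $\enc(\Gamma)$ of the encodings of its members.

A family $Z\subseteq\Omega^J$ has density $\dens Z=|Z|/|\Omega|^{|J|}$. Its \emph{link} at $\tau$ is $Z_\tau=\{\sigma\setminus\tau:\tau\subseteq\sigma\in Z\}$. We call $Z$ \emph{spread} if it is nonempty and $|Z_\tau|\le(C/|\Omega|)^{|\tau|}|Z|$ for all $\tau$. A set of items \emph{hits} a family of terms if it contains one of them.

For $f\colon\Omega^J\to\mathbb{R}$ and $I\subseteq J$, let $f_I$ be the average of $f$ over the blocks outside $I$. If $Z$ is spread and $f=1_Z/\dens Z$, then under the uniform distribution
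\begin{equation}\label{eq:spread}
\E f=1,\qquad 0\le f_I\le C^{|I|},\qquad \E f_I^2\le C^{|I|}.
\end{equation}

\begin{lemma}\label{lem:core}
If $\dens Z>C^{-r}$, then $Z_\tau$ is spread for some term $\tau$ with $|\tau|<r$.
\end{lemma}
\begin{proof}
Choose a maximal $\tau$ with $|Z_\tau|\ge(C/|\Omega|)^{|\tau|}|Z|$; the empty term satisfies this inequality. By maximality $Z_\tau$ is spread. Moreover $1\ge\dens Z_\tau\ge C^{|\tau|}\dens Z$, so $|\tau|<r$.
\end{proof}

\begin{definition}
A random set $\Gamma$ of items is \emph{$\eta$-hitting} if
\[
\Pr[\tau\subseteq\Gamma\text{ and }\Gamma\text{ does not hit }Z]\le\eta\,|\Omega|^{-|\tau|}
\]
whenever $|\tau|\le\ell$, the set $J$ is nonempty and disjoint from $\dom\tau$, $|\tau|+|J|\le2\ell$, and $Z\subseteq\Omega^J$ is spread.

A family $\cF$ of terms of size at most $\ell$ is \emph{sparse} if $\dens(\cF\cap\Omega^J)_\tau\le C^{-(|J|-|\tau|)}$ whenever $\dom\tau\subseteq J$.
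\end{definition}

\begin{lemma}\label{lem:approx}
Let $x\in\Omega^{[B]}$ be a random term that is uniform on every set of $2\ell$ blocks, and let $\Gamma$ be $\eta$-hitting. For every monotone real circuit $h$ of size $s$ there is a sparse family $\cF$ with
\begin{align*}
\Pr[h(\enc x)=1]&\le\Pr[x\text{ hits }\cF]+sB^{2\ell}C^{-\ell},\\
\Pr[\Gamma\text{ hits }\cF]&\le\Pr[h(\enc\Gamma)=1]+(s+1)(B+1)^\ell\eta .
\end{align*}
\end{lemma}
\begin{proof}
To each node $g$ we assign a real function $\varphi_g$ on terms of size at most $\ell$. For a set $A$ of items, put $\varphi_g[A]=\max_{\tau\subseteq A}\varphi_g(\tau)$. Outside some error events, we will have
\begin{equation}\label{eq:invariant}
\varphi_g[x]\ge g(\enc x)\qquad\text{and}\qquad\varphi_g[\Gamma]\le g(\enc\Gamma).
\end{equation}
For a variable or constant, set $\varphi_g(\tau)=g(\enc\tau)$. Then both inequalities are equalities.

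For a gate $g=\mathrm{op}(g_1,g_2)$, put $\psi(A)=\mathrm{op}(\varphi_{g_1}[A],\varphi_{g_2}[A])$, which is nondecreasing in $A$. Define
\[
\varphi_g(\tau)=\max_Z\ \min_{\sigma\in Z}\psi(\tau\cup\sigma).
\]
Here $Z$ ranges over the spread subsets of $\Omega^{J\setminus\dom\tau}$, for all $J\supseteq\dom\tau$ of size $2\ell$. Such sets exist, since the full set is spread. Fix a maximiser $Z(\tau)$.

Suppose $\Gamma$ hits $Z(\tau)$ for every $\tau\subseteq\Gamma$. Then $\varphi_g[\Gamma]\le\psi(\Gamma)$, which propagates the second inequality in~\eqref{eq:invariant}. The supposition fails with probability at most $\sum_\tau\eta|\Omega|^{-|\tau|}\le(B+1)^\ell\eta$.

For $|J|=2\ell$, let $E_J=\{\sigma\in\Omega^J:\psi(\sigma)>\varphi_g[\sigma]\}$. We claim that $\dens E_J\le C^{-\ell}$. Otherwise Lemma~\ref{lem:core} gives a spread link $(E_J)_\tau$ with $|\tau|<\ell$. Among the members of $E_J$ containing $\tau$, take $\sigma$ with the least value of $\psi$. Then $\varphi_g[\sigma]\ge\varphi_g(\tau)\ge\psi(\sigma)$, a contradiction.

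Thus $x$ hits some $E_J$ with probability at most $B^{2\ell}C^{-\ell}$. If it hits none, choose $\sigma\subseteq x$ of size $2\ell$ that contains terms attaining $\varphi_{g_1}[x]$ and $\varphi_{g_2}[x]$. Then $\varphi_g[x]\ge\varphi_g[\sigma]\ge\psi(\sigma)=\psi(x)$, which propagates the first inequality.

At the output, let $\cG=\{\tau:\varphi_h(\tau)\ge1\}$. As long as there are $\tau\notin\cG$ and a spread family $Z$ on other blocks with $\tau\cup\sigma\in\cG$ for all $\sigma\in Z$, add $\tau$ to $\cG$. Each term is added at most once. So, except with a further probability $(B+1)^\ell\eta$, the set $\Gamma$ hits the final family only if it hits the initial one.

Let $\cF$ consist of the inclusion-minimal members of the final family. Both stated inequalities follow. If $\cF$ were not sparse, then Lemma~\ref{lem:core} would give a spread link of some $\cF\cap\Omega^J$ at a term of size less than $|J|$. That term would lie in $\cG$, contradicting minimality.
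\end{proof}

\section{A Polynomial Rank Gap}\label{sec:rank}

Fix a connected graph $G$ on $\{0,\dots,v\}$ with $v\ge1$, and an integer $\kappa\ge1$. Set
\[
L=2\kappa^2,\qquad S=12vL^2+2,\qquad T=S+4L .
\]
Let $p$ be the least prime with $p>vT$ and $p\equiv1\pmod3$. By the prime number theorem for progressions, $p=O(vT)$. Write $\F=\F_p$, and regard the vertices as elements of $\F$.

\subsection{The Matrix Space}

\paragraph{Words.}
A \emph{word} over a field $\K\supseteq\F$ is a sequence $\mu=(\mu_0,\dots,\mu_T)$ in $\K[X,Y]$ that satisfies the conditions below. For a polynomial $h=\sum_jh_jz^j$ of degree at most $T$, we write $\mu(h)=\sum_jh_j\mu_j$; the coefficients $h_j$ may involve other variables.
\begin{enumerate}
\item[(W1)] $\deg_X\mu_j\le v(T-j)$ and $\deg_Y\mu_j\le vj$.
\item[(W2)] $\mu((z-1)^rz^i)$ is divisible by $(X-Y)^r$ whenever $r+i\le T$.
\item[(W3)] For each edge $\{a,a'\}$, the polynomial $\mu((1+z+z^2)^rz^i)$ lies in the ideal $(X-a,Y-a')^r$ whenever $2r+i\le T$.
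\end{enumerate}
Listing the coefficients allowed by (W1) identifies the words over $\F$ with a subspace of $\F^D$, where $D=\poly(v,\kappa)$. Let $e\in\F^D$ be the unit vector with $e^\top\mu=\mu_0(0,0)$.

\paragraph{Matrices.}
We read a matrix $M\in\F^{D\times D}$ as an array of polynomials $M_{ij}\in\F[X,Y,X',Y']$, so that $\mu\nu^\top$ has entries $\mu_i(X,Y)\nu_j(X',Y')$. Define $M(z^iz'^j)=M_{ij}$ and extend linearly. Let $\mathfrak d$ be the ideal $(X-X',Y-Y')$. The space $\cU$ consists of the matrices whose rows and columns are words and which satisfy
\begin{equation}\label{eq:diag}
M\big((z-z')^rz^iz'^j\big)\in\mathfrak d^{\,r}\qquad\text{whenever } i+r\le T\text{ and }j+r\le T .
\end{equation}
After an affine change of variables, each ideal membership says that certain coefficients vanish. So $\cU$ is defined by $\poly(v,\kappa)$ explicit linear equations.

We need two simple facts. For a word $\mu$, its \emph{middle} is the functional $\tilde\mu(h)=\mu(z^Lh)$ on polynomials of degree at most $T-2L$.

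\begin{lemma}\label{lem:middle}
A nonzero word has a nonzero middle.
\end{lemma}
\begin{proof}
Suppose $\mu_j=0$ for $L\le j\le T-L$, and put $r=T-2L>vL$. If $\mu_j\ne0$ for some $j<L$, take the largest such $j$. Then $\mu((z-1)^rz^j)=\pm\mu_j$. By (W2) this is divisible by $(X-Y)^r$, although $\deg_Y\mu_j\le vL$. If $\mu_j\ne0$ for some $j>T-L$, take the smallest such $j$. Then $\mu((z-1)^rz^{j-r})=\mu_j$, and $\deg_X\mu_j\le vL$ gives the same contradiction.
\end{proof}

\begin{lemma}[Wronskian criterion]\label{lem:wronskian}
Let $f=\sum_{s=1}^\rho a_s(X,Y)\,b_s(X',Y')$, where $\rho\le\kappa$ and the $a_s,b_s$ are polynomials over $\F$ with $\deg b_s<p$. If $f\in\mathfrak d^{\,\kappa}$, then $f=0$.
\end{lemma}
\begin{proof}
Let $V_r\subseteq\F(X,Y)^\rho$ be the $\F(X,Y)$-span of the partial derivatives of $b=(b_s(X,Y))_s$ of order at most $r$. If $V_r=V_{r+1}$, then $V_r$ is closed under differentiation. Counting dimensions, $V_{\kappa-1}$ contains every derivative of $b$. Since $f\in\mathfrak d^{\,\kappa}$, the vector $(a_s)_s$ is orthogonal to $V_{\kappa-1}$. So all derivatives of $f$ in $X',Y'$ vanish at $(X',Y')=(X,Y)$. The degree of $f$ in these variables is less than $p$, so Taylor's formula gives $f=0$.
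\end{proof}

\subsection{The Gap}

\begin{theorem}\label{thm:rank}
The prime $p>\kappa$, the vector $e$ and a basis of $\cU$ can be computed in time $\poly(v,\kappa)$. Moreover:
\begin{enumerate}
\item if $G$ is 3-colourable, then $ww^\top\in\cU$ for some $w$ with $e^\top w=1$;
\item otherwise, every nonzero matrix in $\cU$ has rank greater than $\kappa$.
\end{enumerate}
\end{theorem}
\begin{proof}
The running time follows from the construction. For item~1, colour $G$ with the cube roots of unity, giving vertex $0$ the colour $1$. Let $Q$ be the polynomial of degree at most $v$ that interpolates the colouring, and put $w_j=Q(X)^{T-j}Q(Y)^j$. Then (W1) holds and $e^\top w=1$. The expressions in (W2), (W3) and~\eqref{eq:diag} are multiples of the $r$th powers of
\[
Q(Y)-Q(X),\qquad Q(X)^2+Q(X)Q(Y)+Q(Y)^2,\qquad Q(Y)Q(X')-Q(X)Q(Y'),
\]
respectively. These lie in $(X-Y)$, $(X-a,Y-a')$ and $\mathfrak d$, as required.

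For item~2, suppose that $M\in\cU$ has rank $\rho$ with $1\le\rho\le\kappa$. We construct a 3-colouring. Write $M=\sum_{s=1}^\rho\mu^s(\nu^s)^\top$, where $(\mu^s)$ and $(\nu^s)$ are linearly independent lists of words. Say that a polynomial in $z$ \emph{annihilates} a middle if the middle vanishes on all its multiples of degree at most $T-2L$.

\paragraph{Step 1: a common recurrence.}
We first find a nonzero $P\in\F[X,Y][z]$, of degree at most $L$ in $z$, with
\begin{equation}\label{eq:rec}
\mu^s(Pz^i)=0\qquad\text{for all } s\text{ and all }0\le i\le T-L .
\end{equation}
Impose~\eqref{eq:rec} only for the first $\kappa$ and the last $\kappa$ values of $i$. This gives at most $2\kappa^2=L$ linear equations over $\F(X,Y)$ in $L+1$ unknowns. Take a nonzero solution and clear denominators.

Consider the array
\[
N_{ij}=M(Pz^iz'^j)=\sum_s\mu^s(Pz^i)\,\nu^s_j(X',Y'),\qquad 0\le i\le T-L,\quad 0\le j\le T.
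\]
Every antidiagonal has an end with $i=0$ or $i=T-L$, and the $\kappa$ entries nearest that end are zero. By~\eqref{eq:diag} with $r=\kappa$, the $\kappa$th finite differences along an antidiagonal lie in $\mathfrak d^{\,\kappa}$. By induction from that end, every $N_{ij}$ lies in $\mathfrak d^{\,\kappa}$. Since $\deg\nu^s_j\le vT<p$, Lemma~\ref{lem:wronskian} gives $N_{ij}=0$. Independence of the $\nu^s$ now yields~\eqref{eq:rec}.

Divide $P$ by the largest possible power of $z$. The result $P_1$ has a nonzero constant coefficient and annihilates every $\tilde\mu^s$. By symmetry, some nonzero polynomial of degree at most $L$ annihilates every $\tilde\nu^s$.

\paragraph{Step 2: isolating a root.}
Let $\K$ be the algebraic closure of $\F(X',Y')$. Regard $\tilde\nu=(\tilde\nu^s)_s$, written in the variables $X',Y'$, as taking values in $\K^\rho$. It is nonzero by Lemma~\ref{lem:middle}. A nonzero annihilator of least degree over $\K$ is therefore nonconstant; write it as $(z-\alpha)R$. Put $c=\tilde\nu(R)$. Then
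\[
\tilde\nu(Rh)=h(\alpha)\,c\qquad\text{whenever }\deg(Rh)\le T-2L,
\]
and $c\ne0$ by minimality.

Thus $\mu=\sum_sc_s\mu^s$ is a nonzero word over $\K$. Its middle is nonzero and is annihilated by $P_1$. For $r\le S$ and $i+r\le T$, condition~\eqref{eq:diag} gives
\begin{equation}\label{eq:point}
\mu\big((z-\alpha)^rz^i\big)=M\big((z-z')^rz^i\,z'^LR(z')\big)\in(X-X',Y-Y')^r .
\end{equation}
The ideal is now taken in $\K[X,Y]$, and $(X',Y')$ is a point of $\K^2$.

\paragraph{Step 3: Hankel determinants.}
Let $\Pi=\sum_{j=0}^d\Pi_jz^j$ be a divisor of $P_1$ over $\K(X,Y)$ of least degree that annihilates $\tilde\mu$. Then $1\le d\le L$ and $\Pi_0\ne0$. Scale $\Pi$ so that its coefficients are coprime polynomials. By Gauss's lemma it divides $P_1$ in $\K[X,Y,z]$. Irreducible polynomials over $\overline\F$ remain irreducible over $\K$, so we may assume $\Pi\in\overline\F[X,Y,z]$.

The middle $\tilde\mu$ induces a functional on $\K(X,Y)[z]/(\Pi)$. Its value on products is a nondegenerate bilinear form, since the radical is an ideal and $\Pi$ is minimal. For $\deg h\le S$, put
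\[
\Delta(h)=\det\big(\tilde\mu(z^{i+j}h)\big)_{0\le i,j<d}.
\]
Then $\Delta(1)\ne0$, and $\Delta(h)/\Delta(1)$ is the determinant of multiplication by $h$. Hence
\begin{equation}\label{eq:norm}
\Delta(h)=\Delta(1)\prod_{\zeta}h(\zeta),
\end{equation}
where $\zeta$ runs over the roots of $\Pi$ with multiplicity. With $g=\Delta(1)/\Pi_d^S$ and a new variable $t$, this gives
\begin{equation}\label{eq:power}
\Delta\big((t-z)^S\big)=g\cdot\Pi(X,Y,t)^S .
\end{equation}
The left side is a polynomial and $\Pi^S$ is primitive, so $g$ is a nonzero element of $\K[X,Y]$.

The determinant $\Delta(1)=g\Pi_d^S$ involves only entries $\mu_j$ with $j\le3L$. By (W1), its $Y$-degree is at most $3vL^2$. Likewise $\Delta(z^S)=g\Pi_0^S$ involves only $j\ge T-3L$, so its $X$-degree is at most $3vL^2$. We conclude that
\begin{equation}\label{eq:small}
\deg g\le6vL^2<S/2,\qquad \Pi_d\in\overline\F[X],\qquad \Pi_0\in\overline\F[Y].
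\end{equation}

\paragraph{Step 4: reading off the colouring.}
Expand $(t-z)^S$ in powers of $t-\alpha$ and $z-\alpha$. By~\eqref{eq:point}, each entry of the determinant in~\eqref{eq:power} vanishes to order at least $S$ at $(X,Y,t)=(X',Y',\alpha)$. So $g\Pi^S$ vanishes there to order at least $dS$. As $\deg g<S$, the polynomial $\Pi$ vanishes there to order at least $d$. Therefore
\[
\Pi(X',Y',t)=\Pi_d(X')\,(t-\alpha)^d .
\]
Since $d<p$, comparing coefficients of $t^{d-1}$ shows that $\alpha\in\overline\F(X',Y')$. The elements $X',Y'$ are algebraically independent over $\overline\F$, so we may rename them $X,Y$ in this identity. By Gauss's lemma and~\eqref{eq:small},
\[
\Pi=\big(Q(X)\,t-Q^*(Y)\big)^d
\]
for nonzero univariate polynomials $Q,Q^*$ over $\overline\F$.

Set $t=1$ in~\eqref{eq:power}. By (W2), $(X-Y)^{dS}$ divides $g\,(Q(X)-Q^*(Y))^{dS}$. Since $\deg g<S$, it follows that $Q^*=Q$. Also $\Delta(1)=gQ(X)^{dS}$ has $X$-degree at most $dvT$. Hence $\deg Q\le vT/S<v+1$.

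Finally, \eqref{eq:norm} gives
\[
\Delta\big((1+z+z^2)^{S/2}\big)=g\cdot\big(Q(X)^2+Q(X)Q(Y)+Q(Y)^2\big)^{dS/2}.
\]
For each edge $\{a,a'\}$, condition (W3) makes the left side vanish at $(a,a')$ to order at least $dS/2>\deg g$. Thus $Q(a)^2+Q(a)Q(a')+Q(a')^2=0$, so $Q(a')$ is $Q(a)$ times a primitive cube root of unity. If $Q$ vanished at one vertex, then by connectivity it would vanish at all $v+1$ vertices, which is impossible. So $a\mapsto Q(a)/Q(0)$ is a proper 3-colouring.
\end{proof}

\section{Learning Lower Bounds}

\subsection{NP-Hardness of Monotone Circuit-Formula Gap Learning}

The following statement implies Theorem~\ref{thm:gap} with $\varepsilon=1/c_0$.

\begin{theorem}\label{thm:main}
There are a constant $c_0$ and a deterministic polynomial-time algorithm with the following property. Given a connected graph $G$ on $\{0,\dots,v\}$ with $v\ge2$, it outputs a circuit sampling a distribution $\cD$ on $\{0,1\}^n\times\{0,1\}$, where $n=v^{c_0}$.
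\begin{enumerate}
\item If $G$ is 3-colourable, one function labels the whole support of $\cD$ correctly. It has a monotone formula of size at most $n$ and depth $O(\log v)$, and a constant-depth monotone threshold circuit of size at most $n$.
\item Otherwise, every monotone real circuit of size at most $2^v$ has accuracy less than $1/2+2^{-v}$.
\end{enumerate}
\end{theorem}

\paragraph{The distribution.}
Put $\ell=v$ and $\kappa=250\ell$, and take $p,D,\cU,e$ from Theorem~\ref{thm:rank}. Set
\[
k=2\ell+1,\qquad B=pk,\qquad C=p^6,\qquad K=p^{18},\qquad \lambda=p^{-\kappa/2}=p^{-125\ell}.
\]
Note that $B+1\le p^2$. The blocks are the pairs $(t,i)\in\F\times[k]$, and the $k$ blocks with the same $t$ form a \emph{group}. Let $\Omega=[K]\times\F^{D\times D}$, so an item places a matrix in one of the $K$ \emph{slots} of a block. There is one Boolean variable for each choice of block, slot, matrix position and field element. An item sets to $1$ the $D^2$ variables that describe its matrix in its slot.

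Orthogonality of matrices refers to $\langle U,A\rangle=\sum_{i,j}U_{ij}A_{ij}$. Recall that $W_b=\cU^\perp+\{bc^\top:c\in\F^D\}$.
\begin{itemize}
\item \emph{The positive term $x$.} Independently for each group, choose $k$ uniform matrices subject to having sum $0$. Place each in an independent uniform slot of its block.
\item \emph{The negative set $\Gamma$.} Choose $b\in\F^D$ uniformly. Independently for each group $t$, choose uniform \emph{centres} $M_{t,1},\dots,M_{t,k}$ subject to having sum $ee^\top$. Fill every slot of block $(t,i)$ with an independent uniform element of $M_{t,i}+W_{b+te}$.
\end{itemize}
The distribution outputs $(\enc x,1)$ or $(\enc\Gamma,0)$, each with probability $1/2$. Since $2\ell<k$, the term $x$ is uniform on any $2\ell$ blocks. Likewise, any $2\ell$ centres are jointly uniform and independent of $b$.

\begin{lemma}\label{lem:yes}
If $G$ is 3-colourable, a constant-depth monotone threshold circuit with $\poly(v)$ size and weights accepts every $\enc x$ and rejects every $\enc\Gamma$.
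\end{lemma}
\begin{proof}
We first build a test for an equation $\sum_{i=1}^rc_ia_i=a$ over $\F$, given the indicators $y_{i,u}=[a_i=u]$. Let $\omega_{i,u}\in\{0,\dots,p-1\}$ represent $c_iu$. Take the OR, over all integers $0\le\theta<pr$ congruent to $a$, of
\[
\Big[\sum_{i,u}\omega_{i,u}y_{i,u}\ge\theta\Big]\wedge\Big[\sum_{i,u}(p-\omega_{i,u})y_{i,u}\ge pr-\theta\Big].
\]
This monotone circuit decides the equation on valid encodings, and it rejects the all-zero input.

Let $w$ be as in Theorem~\ref{thm:rank}, and call $w^\top Aw$ the \emph{value} of a matrix $A$. For each block and each $a\in\F$, take the OR over its slots of the test ``the value is $a$''. If all matrices in the block have the same value, these $p$ bits are the indicators of that value. For each group, feed the bits into the test ``the $k$ values sum to $0$''. Output the AND over all groups.

The circuit accepts $\enc x$. For $\Gamma$, consider the group $t=-w^\top b$. Here $w^\top(b+te)=0$ and $ww^\top\in\cU$, so every matrix in $W_{b+te}$ has value $0$. Each block of this group therefore has a single value, that of its centre. These values sum to $(e^\top w)^2=1$, and the circuit rejects.
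\end{proof}

For the next three lemmas, assume that $G$ is not 3-colourable. Let $H$ consist of $b$ and all the centres. Given $H$, the slots of $\Gamma$ are independent. For a set $J$ of blocks and a slot vector $c\in[K]^J$, let $A_c$ be the tuple of matrices of $\Gamma$ in those slots. For a function $F$ of such tuples, $\E F$ is its uniform average, and $F_I$ is its uniform average over the matrices outside $I$.

\begin{lemma}\label{lem:mixing}
Let $|J|\le2\ell$ and $F,F'\colon(\F^{D\times D})^J\to[0,\Lambda]$. If $c,c'\in[K]^J$ agree exactly on $I\subseteq J$, then
\begin{align}
\E_H\big|\E[F(A_c)\mid H]-\E F\big|&\le\Lambda\lambda,\label{eq:one}\\
\E_H\big|\E[F(A_c)F'(A_{c'})\mid H]-\E[F_IF'_I]\big|&\le3\Lambda^2\lambda.\label{eq:two}
\end{align}
\end{lemma}
\begin{proof}
Expand $F$ in additive characters, indexed by tuples $U=(U_j)_{j\in J}$ of matrices. Say that $U$ \emph{survives} if $U_j\perp W_{b+te}$ for each block $j=(t,i)\in J$. Averaging over the cosets removes the other characters and evaluates the surviving ones at the centres. The centres in $J$ are uniform and independent of $b$, so Parseval's identity gives
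\[
\E_H\big|\E[F(A_c)\mid H]-\E F\big|^2=\sum_{U\ne0}|\widehat F(U)|^2\Pr_b[U\text{ survives}].
\]
Suppose $U_j\ne0$. Survival requires $U_j\in\cU$ and $(b+te)^\top U_j=0$. Nonzero members of $\cU$ have rank greater than $\kappa$, so this has probability at most $p^{-\kappa}=\lambda^2$. This proves~\eqref{eq:one}.

For~\eqref{eq:two}, let $A$ be the tuple of matrices in the shared slots. Given $H$ and $A$, the two factors are independent. The conditional mean of the first is the coset average of $F(A,\cdot)$ over $J\setminus I$. The tuple $A$ is independent of $b$ and the centres in $J\setminus I$, taken jointly. By~\eqref{eq:one}, this conditional mean therefore differs from $F_I(A)$ by at most $\Lambda\lambda$ in expectation. The same holds for $F'$. Replacing both factors costs $2\Lambda^2\lambda$. Applying~\eqref{eq:one} to $F_IF'_I$ costs a further $\Lambda^2\lambda$.
\end{proof}

For $f\colon\Omega^J\to\mathbb{R}_{\ge0}$, let $f^c$ be the function of the matrices obtained by fixing the slot vector $c$. Summing first over all pairs that agree on $I$, and then dropping nonnegative terms, gives
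\begin{equation}\label{eq:pairs}
\sum_{c,c'\text{ agreeing exactly on }I}\E\big[(f^c)_I\,(f^{c'})_I\big]\le K^{2|J|-|I|}\,\E f_I^2 .
\end{equation}

\begin{lemma}\label{lem:hitting}
The set $\Gamma$ is $p^{-10\ell}$-hitting.
\end{lemma}
\begin{proof}
Let $Z\subseteq\Omega^J$ be spread, with $r=|J|\le2\ell$. Put $f=1_Z/\dens Z\le C^r$ and $\Phi_c=f^c(A_c)$. If some $\Phi_c$ is positive, then $\Gamma$ hits $Z$. Call $H$ \emph{good} if, for all $c,c'$ with agreement set $I$,
\[
\E[\Phi_c\mid H]\ge\E f^c-\tfrac14\qquad\text{and}\qquad \E[\Phi_c\Phi_{c'}\mid H]\le\E\big[(f^c)_I(f^{c'})_I\big]+1 .
\]
By Lemma~\ref{lem:mixing} and Markov's inequality, $H$ is bad with probability at most $7(KC)^{4\ell}\lambda=7p^{-29\ell}$.

Fix a good $H$. We search for a member of $Z$ in $p^3$ rounds. In each round, choose an independent uniform set of $m=p^7$ slots in every block of $J$, and reveal their contents. Call $c$ \emph{fresh} if it uses no slot chosen in an earlier round. Let $\Phi$ be $m^{-r}$ times the sum of $\Phi_c$ over the fresh $c$ in the product of the chosen sets.

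Condition on the earlier rounds; this does not affect the contents of unrevealed slots. Each slot is used by at most a $C/K$ fraction of $Z$, so
\[
\E\Phi\ge1-r\,p^3m\,\frac CK-\frac14\ge\frac12 .
\]
Two vectors with agreement set $I$ are both chosen with probability at most $(m/K)^{2r-|I|}$. By~\eqref{eq:pairs} and~\eqref{eq:spread}, and since $m\ge rC$,
\[
\E\Phi^2\le\sum_{I\subseteq J}m^{-|I|}\big(C^{|I|}+1\big)\le2(1+C/m)^r\le6 .
\]
So each round succeeds with conditional probability at least $(\E\Phi)^2/\E\Phi^2\ge1/24$. Since $p>250\ell$,
\[
\Pr[\Gamma\text{ does not hit }Z]\le7p^{-29\ell}+\exp(-p^3/24)\le8p^{-29\ell}.
\]

Now let $\tau$ be a term on blocks outside $J$, with $|\tau|\le\ell$ and $|\tau|+r\le2\ell$. The centres in $\dom\tau$ are uniform even given $b$ and the contents of $J$. Hence the event $\tau\subseteq\Gamma$ is independent of those contents, and it has probability $(K/|\Omega|)^{|\tau|}$. The lemma follows from $8K^\ell p^{-29\ell}\le p^{-10\ell}$.
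\end{proof}

\begin{lemma}\label{lem:compare}
Every sparse family $\cF$ satisfies $\Pr[x\text{ hits }\cF]\le\Pr[\Gamma\text{ hits }\cF]+p^{-8\ell}$.
\end{lemma}
\begin{proof}
Let $\beta=\Pr[\Gamma\text{ hits }\cF]$. If $\emptyset\in\cF$, then $\beta=1$ and we are done. Otherwise fix $J$ of size $r\in[1,\ell]$. Let $f$ be the indicator of $\cF\cap\Omega^J$, let $\delta_J=\E f$, and put $\Phi=\sum_cf^c(A_c)$.

We have $\E\Phi=K^r\delta_J$. Sparsity gives $\E f_I^2\le\delta_JC^{-(r-|I|)}$. By~\eqref{eq:two} and~\eqref{eq:pairs},
\[
\E\Phi^2\le\sum_{I\subseteq J}K^{2r-|I|}\delta_JC^{-(r-|I|)}+3\lambda K^{2r}\le K^{2r}\big(\delta_J(2/C)^r+3\lambda\big).
\]
Cauchy--Schwarz gives $(\E\Phi)^2\le\beta\,\E\Phi^2$. Hence $\delta_J^2\le\beta\delta_J(2/C)^r+3\lambda$, and so $\delta_J\le\beta(2/C)^r+\sqrt{3\lambda}$. Summing over $J$,
\[
\Pr[x\text{ hits }\cF]\le\beta\big((1+2/C)^B-1\big)+(B+1)^\ell\sqrt{3\lambda}\le\beta+p^{-8\ell}.\qedhere
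\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is 3-colourable, use Lemma~\ref{lem:yes}. Replacing each threshold gate by a monotone formula of logarithmic depth gives a formula of depth $O(\log v)$.

Otherwise, let $h$ have size $s\le p^\ell$. Lemmas~\ref{lem:approx}, \ref{lem:hitting} and~\ref{lem:compare} give
\[
\Pr[h(\enc x)=1]-\Pr[h(\enc\Gamma)=1]\le sp^{-2\ell}+(s+2)p^{-8\ell}\le2p^{-\ell}.
\]
So the accuracy of $h$ is at most $1/2+p^{-\ell}$.

An example is determined by its label and $\poly(v)$ independent uniform field elements, using spanning sets for the subspaces. The sampling circuit obtains each element by reducing a sufficiently long random integer modulo $p$. This creates no example outside the support, and it changes the distribution by at most $p^{-\ell}$ in total variation. We have $2p^{-\ell}<2^{-v}$ and $p^\ell>2^v$. Finally, pad the examples with zeros to length $v^{c_0}$, for a large enough constant $c_0$.
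\end{proof}

\subsection{From Gap Learning to Circuit Size}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Draw $m$ examples from $\cD$, where $n^2\le m\le2^v$. If $G$ is 3-colourable, a monotone formula of size $n$ fits all of them. Otherwise, a fixed monotone circuit of size at most $m$ fits them with probability at most $(3/4)^m$. There are $2^{O(s\log m)}$ monotone Boolean circuits with at most $s\le m$ gates. By a union bound, with high probability every consistent monotone circuit has size $\Omega(m/\log m)$.

The gap is therefore $\Omega(m/(n\log m))$, for circuits and for formulas. For item~1, take $m=n^{\lceil2/\delta\rceil}$, so that $v=m^{\Omega(\delta)}$. For item~2, take $\log_2m=\lceil v^{1/(a+2)}\rceil$. Then $n=(\log m)^{O(a+1)}$ and $m^{(\log m)^a}=2^{o(v)}$.
\end{proof}

\subsection{From Gap Learning to PAC-Learning}

\begin{proof}[Proof of Theorem~\ref{thm:pac}]
Suppose a learner has running time $t\le2^v$ and advantage $\gamma\ge2^{1-v}$. Run it for $t$ steps on samples from $\cD$, and reject if it does not output a circuit of the required kind. Otherwise, estimate the accuracy of its output on $O(1/\gamma^2)$ fresh examples.

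If $G$ is 3-colourable, this accuracy is at least $1/2+\gamma$ with probability at least $2/3$. If not, it is always below $1/2+\gamma/2$. So 3-colouring is decided in randomised time $\poly(t,1/\gamma,v)$. Item~1 follows because $\NP\subseteq\mathsf{BPP}$ implies $\NP=\mathsf{RP}$. Item~2 follows because $v=n^\varepsilon$.

For item~3, pad the examples to $n'=2^{\lceil v^{1/(a+2)}\rceil}$ bits. Then $n'^{(\log n')^a}=2^{o(v)}$, and the target formula has size $(\log n')^{O(a+1)}$. This handles the first class. For the second, cut the formula into $O(a+1)$ layers of depth at most $(\log_2v)/(2a+4)$. Each piece has at most $v^{1/(2a+4)}$ inputs. Replacing every piece by its monotone DNF gives a circuit of depth $O(a+1)$ and, for large $v$, size at most $n'$.
\end{proof}

\subsection{Monotone DNFs}

Manurangsi~\cite{M18} proved, by a gap reduction, that the following holds under the Small-Set Expansion Hypothesis. Unless $\NP\subseteq\mathsf{BPP}$, for no $\xi>0$ can the size of the largest balanced biclique in a bipartite graph with $v$ vertices per side be approximated within $v^{1-\xi}$ in randomised polynomial time. Theorem~\ref{thm:dnf} is thus a consequence of the next, unconditional, statement.

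\begin{theorem}
Suppose monotone DNFs can be PAC-learned by monotone circuits in polynomial time. Then, for some $\xi\in(0,1/2)$, a randomised polynomial-time algorithm distinguishes bipartite graphs with $v$ vertices per side that have a biclique with both sides of size at least $v^{1-\xi}$ from those that have none with both sides of size at least $\sqrt v$.
\end{theorem}
\begin{proof}
By complementing inputs and labels and dualising the hypothesis, we can learn monotone CNFs of size $n$ in time $n^c$, for some integer $c\ge1$. Put
\[
\ell=20c,\qquad R=30\ell^2,\qquad \xi=\frac1{20(R+3)},\qquad \chi=\lceil v^\xi\rceil,\qquad C=v^{1/4},
\]
and let $v$ be large. Take $\chi^{R+1}$ groups of $\chi^2$ blocks each, so that $B\le v^{1/16}$. Let $\Omega$ be the left side of the graph, and encode each item by its own variable. Then $n=Bv\le v^2$.

The positive term $x\in\Omega^{[B]}$ is uniform. For a right vertex $y$, let $\overline N(y)\subseteq\Omega$ be its set of non-neighbours. To form $\Gamma$, choose $R$ independent uniform right vertices for each group, and put the union of their sets $\overline N(y)$ into every block of that group. As before, output $(\enc x,1)$ or $(\enc\Gamma,0)$ with equal probability.

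\paragraph{A large biclique.}
Let $U\times W$ be a biclique with both sides of size at least $v/\chi$. Consider the CNF with one clause per group, namely the OR of the items of that group whose vertex is in $U$. It has size at most $n$. It rejects $x$ with probability at most $\chi^{R+1}\exp(-\chi)$. It rejects $\Gamma$ whenever some group chooses all its right vertices in $W$, which fails with probability at most $\exp(-\chi)$. So polynomially many examples are $o(1)$-close in distribution to examples labelled by this CNF. The learner therefore reaches accuracy $3/4-o(1)$ with probability $2/3-o(1)$.

\paragraph{No biclique with sides of size $\sqrt v$.}
Put $\delta=v^{-1/2}$. For $U\subseteq\Omega$, let $\pi(U)$ be the probability that $\overline N(y)$ meets $U$, for uniform $y$. By assumption, $\pi(U)\ge1-\delta$ whenever $\dens U\ge\delta$.

Choose a maximal set $E$ with $\dens E\le2\delta$ and $\pi(E)\le\dens E/(4\delta)$. Then $\pi(E)\le1/2$, so $\dens E<\delta$. By maximality and subadditivity of $\pi$, every $U$ disjoint from $E$ with $\dens U\le\delta$ has $\pi(U)\ge\dens U/(4\delta)$. Let $\Lambda$ be a list of $m=\lfloor1/(4\delta)\rfloor$ independent uniform elements of $\Omega$. Combining the two ranges of densities,
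\begin{equation}\label{eq:hybrid}
\pi(U)\ge\Pr[\Lambda\text{ meets }U]-\delta\qquad\text{for all }U\subseteq\Omega\setminus E .
\end{equation}

Let $Z\subseteq\Omega^J$ be spread, with $|J|\le2\ell$, and let $Z'$ consist of its members that avoid $E$. Take independent lists $(\Lambda_j)_{j\in J}$, and let $\Phi$ be the average of $1_{Z'}/\dens Z$ over their product. By~\eqref{eq:spread},
\[
\E\Phi\ge1-2\ell C\delta,\qquad \E\Phi^2\le\sum_{I\subseteq J}m^{-|I|}C^{|I|}\le(1+C/m)^{2\ell}.
\]
Hence the product misses $Z'$ with probability $O(v^{-1/4})$.

Replace the lists, one at a time, by sets $\overline N(y_j)$ with independent $y_j$. When the other sets are fixed, the product meets $Z'$ exactly when the $j$th set meets a fixed subset of $\Omega\setminus E$. By~\eqref{eq:hybrid}, each replacement costs at most $\delta$. So $\prod_j\overline N(y_j)$ misses $Z$ with probability at most $v^{-1/5}$.

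Since $R=2\ell\cdot15\ell$, the set $\Gamma$ contains $15\ell$ independent products of this kind. It therefore misses $Z$ with probability at most $v^{-3\ell}$, and so it is $v^{-2\ell}$-hitting.

A sparse family either contains $\emptyset$, in which case $\Gamma$ always hits it, or is hit by $x$ with probability at most $(1+1/C)^B-1=o(1)$. For circuits of size $s\le n^c\le v^{2c}$, the errors in Lemma~\ref{lem:approx} total at most $sv^{-\ell/8}+(s+1)v^{-\ell}=o(1)$. Thus every hypothesis the learner can output has accuracy at most $1/2+o(1)$. Testing its output on fresh examples, and repeating, distinguishes the two cases.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABFKP08} M.~Alekhnovich, M.~Braverman, V.~Feldman, A.~Klivans and T.~Pitassi. The complexity of properly learning simple concept classes. \emph{J. Comput. Syst. Sci.} 74, 2008.
\bibitem{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194, 2021.
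\bibitem{ABX08} B.~Applebaum, B.~Barak and D.~Xiao. On basing lower-bounds for learning on worst-case assumptions. \emph{FOCS}, 2008.
\bibitem{AM20} A.~Atserias and M.~M\"uller. Automating Resolution is NP-hard. \emph{J. ACM} 67, 2020.
\bibitem{BGHMRS15} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer. Making the long code shorter. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{CRGS26} B.~Cavalar, S.~F.~de Rezende, M.~Gray and R.~Santhanam. ETH-hardness of learning monotone circuits and approximating their size. \emph{CCC}, 2026. arXiv:2607.12331.
\bibitem{CKR22} B.~Cavalar, M.~Kumar and B.~Rossman. Monotone circuit lower bounds from robust sunflowers. \emph{Algorithmica} 84, 2022.
\bibitem{GGKS20} A.~Garg, M.~G\"o\"os, P.~Kamath and D.~Sokolov. Monotone circuit lower bounds from Resolution. \emph{Theory Comput.} 16, 2020.
\bibitem{GRT26} V.~Guruswami, X.~Ren and S.~Tang. Strong inapproximability for a promise rank problem. arXiv:2605.11545, 2026.
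\bibitem{HR00} D.~Harnik and R.~Raz. Higher lower bounds on monotone size. \emph{STOC}, 2000.
\bibitem{H22} S.~Hirahara. NP-hardness of learning programs and partial MCSP. \emph{FOCS}, 2022.
\bibitem{ILO20} R.~Ilango, B.~Loff and I.~C.~Oliveira. NP-hardness of circuit minimization for multi-output functions. \emph{CCC}, 2020.
\bibitem{IPZ01} R.~Impagliazzo, R.~Paturi and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63, 2001.
\bibitem{KV94} M.~Kearns and L.~Valiant. Cryptographic limitations on learning Boolean formulae and finite automata. \emph{J. ACM} 41, 1994.
\bibitem{KS17} S.~Khot and R.~Saket. Hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. \emph{SIAM J. Comput.} 46, 2017.
\bibitem{LMMPZ22} S.~Lovett, R.~Meka, I.~Mertz, T.~Pitassi and J.~Zhang. Lifting with sunflowers. \emph{ITCS}, 2022.
\bibitem{M18} P.~Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the Small Set Expansion Hypothesis. \emph{Algorithms} 11, 2018.
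\bibitem{O26} OpenAI. Hardness of the closest vector problem within $n^{1/400}$. Chapter~7 of \emph{Ten advances in mathematics and theoretical computer science}, report, 2026.
\bibitem{P97} P.~Pudl\'ak. Lower bounds for resolution and cutting plane proofs and monotone computations. \emph{J. Symb. Log.} 62, 1997.
\bibitem{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the Unique Games Conjecture. \emph{STOC}, 2010.
\bibitem{R85} A.~A.~Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Dokl. Akad. Nauk SSSR} 281, 1985.
\bibitem{V84} L.~G.~Valiant. Short monotone formulae for the majority function. \emph{J. Algorithms} 5, 1984.
\end{thebibliography}

\end{document}
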